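\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\cR}{\check R}
\newcommand{\cP}{\mathcal P}
\newcommand{\End}{\operatorname{End}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Yang--Baxter spin chains are massless]{Rational and hyperbolic Yang--Baxter spin chains are massless}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the infinite spin chain attached to a unitary module over the
Yangian of any simple Lie algebra has no spectral gap in any ground state,
provided that the $R$-matrix is regular. On a ring of $L$ sites the gap is
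$O(\log L/L)$. For every regular unitary $R$-matrix of rational or hyperbolic
type, with or without symmetry, each fixed low-lying level of the open chain
approaches the ground level. The proofs use no Bethe ansatz.
\end{abstract}
\maketitle

\section{Introduction}

The quantum inverse scattering method attaches a spin chain to each regular
solution of the Yang--Baxter equation. One of its oldest working rules is that the
type of the solution decides the phase of the chain. A massive chain should have an
$R$-matrix which is periodic in the real rapidity, and rational or hyperbolic
$R$-matrices should give massless chains. The rule is supported by Bethe ansatz
calculations, made model by model \cite{Su75,Ta,Ba,OW}, which in general assume the
shape of the Bethe roots.

The rule also underlies the algebraic approach to infinite chains. In the massive
XXZ chain, the corner Hamiltonian is identified with the grading operator of a quantum
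affine algebra \cite{JM}. Iohara \cite{Io} introduced the centrally extended Yangian
double with the infinite XXX chain in view. He found that it has no grading operator,
and that the Fourier components of its $\mathfrak{sl}_N$ vertex operators lose their
meaning. Such behaviour is expected of a massless theory, where continuous modes replace
discrete ones (cf.\ \cite{KLP}). To our knowledge, however, there has been no proof that
Yangian chains are massless in general. We give one here. The results fall under
three headings.

\smallskip
\noindent{\bf 1. Almost conserved spins.}
For any regular unitary $R$-matrix, the corner Hamiltonian transforms the first $m$ spins of
a long open chain into a full matrix algebra whose commutator with the Hamiltonian is
bounded by the derivative of the $R$-matrix (Theorem \ref{main}). In the rational and
hyperbolic cases this derivative tends to zero at large rapidity. Hence every fixed level
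approaches the ground level, and the free energy is not exponentially activated
(Corollaries \ref{levels} and \ref{free}).

\smallskip
\noindent{\bf 2. The infinite chain.}
Suppose that $R(\infty)=1$, as is the case for Yangians. Then in \emph{every} ground state
of the infinite chain, the nonzero spectrum of the Hamiltonian accumulates at $0$
(Theorem \ref{infinite}). In a pure translation invariant ground state the spectrum is
$[0,\infty)$. In particular no Yangian chain lies in a Haldane phase or in a massive
dimerized phase.

\smallskip
\noindent{\bf 3. The gap on a ring.}
For a Yangian chain on a ring of $L$ sites, the two lowest levels differ by at most
$C\log L/L$ (Theorem \ref{ring}). Up to the logarithm, this is the order which conformal
field theory predicts for the antiferromagnets. The obstruction to a gap is a Schwinger
term between the charges of $\g$ and the first Yangian generators.

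\smallskip
The plan is the following. Section 2 fixes the class of $R$-matrices and gives
examples for every simple Lie algebra. Sections 3, 4 and 5 treat the three topics
above. Section 6 discusses what remains open. Appendix A proves a propagation bound for
linearly growing couplings, and Appendix B collects two facts on gapped rings.

The closest rigorous results are those of Lieb--Schultz--Mattis type
\cite{LSM,AL,OTT}, including the bound $C\log L/L$ of Hastings \cite{Ha} (see also
\cite{NS07}). They require a projective action on each site or a fractional filling, and
they allow a gap above finitely many ground states. They say nothing about the integer spin
Takhtajan--Babujian chains, the vector chains of $\mathfrak{so}_{2n+1}$, or the chains of
types $G_2,F_4,E_8$. Much finer information is known for the spin $\frac12$ XXZ chain
\cite{Ko} and the planar Potts models \cite{DST}, by methods special to them. The boost
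operator is due to Tetel'man \cite{Te} and Sogo--Wadati \cite{SW}, and its relation to Baxter's
corner transfer matrix is explained by Thacker \cite{Th}. The energy filters of Sections 4 and 5
follow Hastings \cite{Ha}, and the use of a Schwinger term to exclude a gap is familiar from
the theory of anomalies. What we add is the boost to large rapidity as a source of almost
conserved spins, and the Schwinger term of the Yangian.

\section{Review of $R$-matrices and Yangians}

\subsection{Unitary $R$-matrices}
Let $V$ be a Hilbert space of finite dimension $d\geq2$, and let $\cP$ be the flip of
$V\otimes V$. For $X\in\End(V\otimes V)$ we write $X_j$ for its copy on the sites $j,j+1$.
We use the braid form $\cR=\cP R$. The letters $c,C$ denote positive constants which may
change from line to line.

\begin{defn}
A \emph{regular unitary $R$-matrix} is a smooth family of unitary operators $\cR(t)$,
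$t\in\mathbb R$, on $V\otimes V$ such that $\cR(0)=1$ and
\begin{equation}\label{YBE}
\cR_1(t)\cR_2(t+s)\cR_1(s)=\cR_2(s)\cR_1(t+s)\cR_2(t).
\end{equation}
It is \emph{rational} if it is a rational function of $t$, and \emph{hyperbolic} if it is a
rational function of $e^{at}$ for some $a>0$.
\end{defn}

Put
\[
b(t)=-i\cR(t)^{-1}\cR'(t),\quad h=b(0),\quad
\beta(t)=\int_0^t\|b'(s)\|\,ds,\quad v=2e\|h\|.
\]
The operators $b(t)$ are self-adjoint, and we assume $h\neq0$. The Hamiltonian of the open
chain on the sites $1,\dots,n$ is
\[ H_n=\sum_{j=1}^{n-1}h_j . \]
Replacing $\cR(t)$ by $\cR(-t)$ changes the sign of $h$, so both signs are covered.
A rational or hyperbolic $\cR$ is bounded, hence holomorphic in $1/t$ or $e^{-at}$ at
$t=+\infty$. Therefore $\beta$ is bounded on $[0,\infty)$, and for $t\ge0$
\begin{equation}\label{decay}
\|b(t)\|\leq C(1+t)^{-2}\quad\text{or}\quad \|b(t)\|\leq Ce^{-at},
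\end{equation}
respectively.

Differentiating \eqref{YBE} at $s=0$ gives Sutherland's equation \cite{Su70}
\begin{equation}\label{Suth}
i(\cR_1\cR_2h_1-h_2\cR_1\cR_2)=\cR_1'\cR_2-\cR_1\cR_2',
\end{equation}
where all arguments equal $t$. Equivalently,
$\cR_2h_1\cR_2^{-1}-\cR_1^{-1}h_2\cR_1=b_1-\cR_2b_2\cR_2^{-1}$.
The first order in $t$ shows that $b'(0)$ is a scalar. The second order then gives
Reshetikhin's condition \cite{KS}
\begin{equation}\label{Resh}
[h_1+h_2,[h_1,h_2]]=b_1''(0)-b_2''(0).
\end{equation}

\begin{ex}
For $0<\gamma<\pi$, the six-vertex $R$-matrix with weights
\[ 1,\qquad \frac{\sinh t}{\sinh(t+i\gamma)},\qquad \frac{\sinh i\gamma}{\sinh(t+i\gamma)} \]
is regular, unitary and hyperbolic. It gives the XXZ chain with anisotropy in $(-1,1)$.
\end{ex}

\subsection{Unitary modules over $Y_\hbar(\g)$}
Let $\g$ be a simple Lie algebra. Choose an orthonormal basis $x^a$ with
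$[x^a,x^b]=if_{abc}x^c$, where $f$ is real and totally antisymmetric. Repeated Lie algebra
indices are summed. For some $\kappa>0$,
\[
f_{abc}f_{a'bc}=\kappa\,\delta_{aa'},\qquad f_{abc}x^bx^c=\tfrac i2\kappa\,x^a .
\]
The Yangian \cite{Dr} is generated by the $x^a$ and by $y^a=J(x^a)$, with
$[x^a,y^b]=if_{abc}y^c$. We take $\hbar=2i$ in the conventions of \cite{Io}, so that
\[ \Delta(y^a)=y^a\otimes1+1\otimes y^a+f_{abc}\,x^b\otimes x^c . \]
For a module $V$, let $V_t$ be the module obtained by replacing $y^a$ with $y^a+tx^a$.

\begin{defn}
A module $V$ of finite dimension $d\geq2$ is \emph{admissible} if $V\otimes V$ is irreducible
and $V$ has an inner product for which all $x^a$ and $y^a$ are self-adjoint.
\end{defn}

An admissible $V$ is irreducible. By \cite{Dr} (see also \cite{GTW}) there is a rational
family of intertwiners $\cR(t):V_t\otimes V\to V\otimes V_t$ which fixes the product of the
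highest vectors, satisfies \eqref{YBE}, and tends to $\cP$ as $t\to\infty$.

\begin{lemma}\label{adm}
If $V$ is admissible, then $\cR$ is a regular unitary $R$-matrix, and
\begin{equation}\label{local}
[h,x_1^a+x_2^a]=0,\qquad [h,\Delta(y^a)]=i(x_1^a-x_2^a).
\end{equation}
\end{lemma}

\begin{proof}
Irreducibility is an open condition, so $V_t\otimes V$ is irreducible for all but finitely many
$t$. For real $t$ the generators are self-adjoint on both $V_t\otimes V$ and $V\otimes V_t$. Thus
$\cR(t)^*\cR(t)$ is a scalar for generic real $t$, and it is $1$ on the highest vector. So $\cR$
has no real pole and is unitary. Schur's lemma gives $\cR(0)=1$. Finally, differentiate
$\cR(t)(\Delta(y^a)+tx_1^a)=(\Delta(y^a)+tx_2^a)\cR(t)$ at $t=0$.
\end{proof}

We call the chain with interaction $h$ or $-h$ a \emph{Yangian chain}.

\begin{ex}
The tensor square of a Kirillov--Reshetikhin module is irreducible (\cite{Ch}, transferred to
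Yangians by \cite{GT}). Such a module is therefore admissible whenever it can be shifted so that
$y^a=0$. This covers:
\begin{enumerate}
\item the modules $V_0(m\Lambda_i)$ of \cite[Example 2.2]{Io}, among them all rectangular
representations of $\mathfrak{sl}_N$ and all spins for $\mathfrak{sl}_2$;
\item the vector representation of $\mathfrak{sp}_{2n}$ and the smallest representations of
$G_2,F_4,E_6,E_7$ \cite{Dr}.
\end{enumerate}
For $E_8$, take Drinfeld's module $\g\oplus\mathbb Cv_0$ \cite{Dr}. On it
$J(x)x'=(x,x')v_0$ and $J(x)v_0=\lambda x$, where $\lambda$ is a negative multiple of $\hbar^2$.
Thus $\lambda>0$, and $\|v_0\|^2=\lambda$ defines the required inner product.
\end{ex}

\section{Almost conserved spins}

In this section $\cR$ is any regular unitary $R$-matrix.

\subsection{The monodromy matrix as a ratio of boosts}
On $V^{\otimes n}$ put
\begin{gather*}
U(t)=\cR_1(t)\cR_2(t)\cdots\cR_{n-1}(t),\\
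K(t)=\sum_{j=1}^{n-2}jh_j+(n-1)b_{n-1}(t),\qquad
K_0=K(0),\qquad K_1=K_0-H_n,\\
G(t)=e^{itK_1}U(t).
\end{gather*}
Here $K_0$ and $K_1$ are corner Hamiltonians based at neighbouring points. Note that $K_1$
acts trivially on the first site.

\begin{lemma}\label{ode}
We have $U'=iUK(t)-iK_1U$. Consequently $G'=iGK(t)$.
\end{lemma}

\begin{proof}
Let $D_j$ be the product $U$ with its $j$-th factor differentiated. By \eqref{Suth},
\[ i(Uh_j-h_{j+1}U)=D_j-D_{j+1},\qquad 1\leq j\leq n-2 . \]
Multiply by $j$ and sum. The result is
\[ iU\sum_{j=1}^{n-2}jh_j-iK_1U=U'-(n-1)D_{n-1}, \]
and $D_{n-1}=iUb_{n-1}(t)$.
\end{proof}

\begin{thm}\label{main}
Let $t\geq0$ and $1\leq m<n$. For $X$ acting on the first $m$ sites, put
$\iota(X)=G(t)XG(t)^{-1}$. Then $\|[H_n,\iota(X)]\|\leq\eta\|X\|$, where
\[ \eta=2m\|b(t)\|+2n\beta(t)\exp\bigl(m-(n-1)e^{-vt}\bigr). \]
In particular, $H_n$ is within $\eta$ in norm of a self-adjoint operator all of whose
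eigenvalues have multiplicity divisible by $d^m$.
\end{thm}

\begin{proof}
Since $U^{-1}K_1U=G^{-1}K_1G$, Lemma \ref{ode} gives
\[ G^{-1}H_nG=-iU^{-1}U'+\bigl(G^{-1}K_0G-K(t)\bigr). \]
We estimate the commutator of each term with $X$. First,
\[ -iU^{-1}U'=\sum_{j=1}^{n-1}W_j^{-1}b_j(t)W_j,\qquad W_j=\cR_{j+1}(t)\cdots\cR_{n-1}(t). \]
The $j$-th summand acts only on sites $\geq j$. So at most $m$ summands fail to commute with $X$,
and they contribute at most $2m\|b(t)\|\,\|X\|$.

Next, $(GKG^{-1})'=GK'G^{-1}$ by Lemma \ref{ode}. Hence
\[
G^{-1}K_0G-K(t)=-(n-1)\int_0^tG(t)^{-1}G(s)\,b_{n-1}'(s)\,G(s)^{-1}G(t)\,ds .
\]
The integrand is an operator on the last bond, evolved by $K$ from time $s$ to time $t$.
By Lemma \ref{LR} with $p=n-1$, its commutator with $X$ has norm at most
$2\|b'(s)\|\,\|X\|\exp(m-(n-1)e^{-vt})$. This proves the estimate.

For the last assertion, average $\iota(X)H_n\iota(X)^{-1}$ over the unitary group of
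$V^{\otimes m}$. The average is within $\eta$ of $H_n$ and commutes with
$\iota(\End V^{\otimes m})$.
\end{proof}

\subsection{The low-lying spectrum}
Let $E_1(n)\leq E_2(n)\leq\cdots$ be the eigenvalues of $H_n$, repeated according to
multiplicity. Theorem \ref{main} and the min--max principle give
\begin{equation}\label{mult}
E_{d^m}(n)-E_1(n)\leq2\eta .
\end{equation}

\begin{cor}\label{levels}
If $\inf_{t\geq0}\|b(t)\|=0$, then $E_k(n)-E_1(n)\to0$ as $n\to\infty$, for every $k$.
Moreover, for large $n$ and $2\leq k\leq e^{\sqrt n/8}$,
\[
E_k(n)-E_1(n)\leq
\begin{cases}
C(\log n)^{-2}\log k&\text{if $\cR$ is rational},\\
Cn^{-a/(2v)}\log k&\text{if $\cR$ is hyperbolic}.
\end{cases}
\]
\end{cor}

\begin{proof}
Take $m=\lceil\log_dk\rceil$ in \eqref{mult}. For the first assertion, let $n\to\infty$ at
fixed $t$ and then take the infimum over $t$. For the second, take $t=(\log n)/(2v)$ and use
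\eqref{decay}. Since $m\leq\sqrt n/4$, the last term of $\eta$ is $O(ne^{-\sqrt n/2})$.
\end{proof}

These low-lying states are not merely boundary states, since they are visible in the bulk free
energy. Put
\[
\varepsilon_0=\lim_{n\to\infty}\frac{E_1(n)}n,\qquad
f(T)=-T\lim_{n\to\infty}\frac1n\log\tr e^{-H_n/T}.
\]
For a gas of massive particles, $\varepsilon_0-f(T)$ is $O(e^{-c/T})$.

\begin{cor}\label{free}
For small $T>0$,
\[
\varepsilon_0-f(T)\geq
\begin{cases}
e^{-C/\sqrt T}&\text{if $\cR$ is rational},\\
T^{C}&\text{if $\cR$ is hyperbolic}.
\end{cases}
\]
\end{cor}

\begin{proof}
Cutting a long chain into blocks of length $n$ changes the Hamiltonian by at most $\|h\|$
per block. Together with \eqref{mult}, this gives
\[ n\bigl(f(T)-\varepsilon_0\bigr)\leq2\|h\|+2\eta-mT\log d . \]
Choose $t$ with $8\|b(t)\|\leq T\log d$, and set
\[ m=\Bigl\lceil\frac{4\|h\|+4}{T\log d}\Bigr\rceil,\qquad n=\lceil(Mme^{vt})^2\rceil . \]
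Then $(n-1)e^{-vt}\geq Mm\sqrt n/2$. If the constant $M$ is large, the last term of $2\eta$ is at
most $1$. It follows that $n(f(T)-\varepsilon_0)\leq-1$, so
$\varepsilon_0-f(T)\geq cT^2e^{-2vt}$. By \eqref{decay} we may take $t=O(T^{-1/2})$ or
$t=O(\log T^{-1})$, respectively.
\end{proof}

\section{The infinite chain}

\subsection{Statement}
Consider the chain on $\mathbb Z$, with translation $\tau$ by one site to the right and time
evolution $\alpha_s$. For a local operator $A$ write $[H,A]=\sum_{j\in\mathbb Z}[h_j,A]$.
A state $\omega$ is a \emph{ground state} if $\omega(A^*[H,A])\geq0$ for all local $A$. In its GNS
representation, $\alpha_s$ is implemented by $e^{isH_\omega}$, where $H_\omega\geq0$ annihilates
the cyclic vector $\Omega$ \cite{BR}. We omit the representation from the notation. If $P$ is the
projection onto $\ker H_\omega$, then for local $A$
\begin{equation}\label{GNS}
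H_\omega AP=[H,A]P,\qquad P[H,A]P=0 .
\end{equation}

\begin{thm}\label{infinite}
Let $\cR$ be a regular unitary $R$-matrix with $\cR(t)\to\cP$ as $t\to+\infty$. Then
\[ \spec H_\omega\cap(0,\varepsilon)\neq\emptyset \]
for every ground state $\omega$ and every $\varepsilon>0$. If $\omega$ is pure and translation
invariant, then $\spec H_\omega=[0,\infty)$. In particular this holds for every Yangian chain.
\end{thm}

No assumption is made on the dimension of $\ker H_\omega$. The proof rests on two lemmas, both
under the hypothesis of the theorem. Put $\delta(t)=\|\cR(t)-\cP\|$. If $A$ acts on $q$ consecutive
sites inside $[1,n-1]$, then
\begin{equation}\label{shift}
\|U(t)AU(t)^{-1}-\tau(A)\|\leq2q\,\delta(t)\|A\| .
\end{equation}
Indeed, let these sites be $p,\dots,p+q-1$. The factors $\cR_j$ with $j\geq p+q$ commute with $A$.
Replacing the next $q$ factors by flips produces $\tau(A)$, which commutes with the factors
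having $j<p$.

\subsection{Two lemmas}

\begin{lemma}\label{bulk}
For every $m$ and $\varepsilon>0$ there is a unital $*$-homomorphism $\iota$ from
$\End V^{\otimes m}$ to the local operators such that $\|[H,\iota(X)]\|\leq\varepsilon\|X\|$.
\end{lemma}

\begin{proof}
Take $\iota$ from Theorem \ref{main}. It remains to consider $h_0$ and $h_n$. Both $K_1$ and
$\tau(X)$ commute with $h_0$, so \eqref{shift} gives
\[ \|[h_0,\iota(X)]\|=\|[h_0,UXU^{-1}]\|\leq4m\,\delta(t)\|h\|\,\|X\| . \]
Lemma \ref{LR} gives
\[ \|[h_n,\iota(X)]\|=\|[G^{-1}h_nG,X]\|\leq2\|h\|\,\|X\|\exp\bigl(m-(n-1)e^{-vt}\bigr). \]
Finally, $\cR_2h_1\cR_2^{-1}$ and $\cR_1^{-1}h_2\cR_1$ have the same limit as $t\to\infty$, namely
$h$ acting on the sites $1,3$. By \eqref{Suth}, $b_1-\cR_2b_2\cR_2^{-1}\to0$. Taking the normalized
partial trace over the sites $2,3$, and over the site $3$, shows that $b(t)=1\otimes u(t)+o(1)$ for
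some one-site operator $u(t)$.

Such a term may be removed from the proof of Theorem \ref{main}. Indeed,
$\cR_2b_2\cR_2^{-1}=b_1+o(1)$ says that
\[ \cR_{j+1}^{-1}b_j\cR_{j+1}=b_{j+1}+o(1). \]
Thus consecutive summands $W_j^{-1}b_jW_j$ of $-iU^{-1}U'$ differ by $o(1)$, uniformly in $j$ and
$n$. The summand with $j=m+1$ commutes with $X$. Hence
$\|[U^{-1}U',X]\|=o(1)\|X\|$ as $t\to\infty$ at fixed $m$, uniformly in $n\geq m+2$. This replaces
the term $2m\|b(t)\|$ of $\eta$. Now choose first $t$ and then $n$ large.
\end{proof}

For rational $\cR$, and so for Yangian chains, the last step is not needed, because
$b(t)\to0$ by \eqref{decay}.

\begin{lemma}\label{trans}
Suppose that $\spec H_\omega\subset\{0\}\cup[\gamma,\infty)$ for some $\gamma>0$. Then
$P\tau(A)P=PAP$ for every local $A$.
\end{lemma}

\begin{proof}
Fix $A$ and $t\geq0$. Let $p$ be large, relabel the sites so that the support of $A$ begins at $p$,
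and take $n=p^2$. We shall prove
\begin{equation}\label{claim}
\|PU(t)AU(t)^{-1}P-PAP\|\to0\qquad(p\to\infty).
\end{equation}
By \eqref{shift}, the lemma then follows on letting $t\to\infty$.

All operators below depend on $p$ and have norm bounded by a power of $p$. All estimates are
uniform for times in $[-t,t]$. Write $B\approx B'$ if $\|B-B'\|=O(p^{-k})$ for every $k$.
Call $B$ \emph{interior} if $B\approx B'$ with $B'$ supported in $[cp,Cp]$ for some constants $c,C$.
Call it \emph{exterior} if $B\approx B'$ with $B'$ supported within distance $\sqrt p$ of $\{0,n\}$.
The commutator of an interior and an exterior operator is $\approx0$.

Conjugation by $e^{isK_0}$ or $e^{isK_1}$ preserves interior operators. To see this, let $B$ be
supported in $[cp,Cp]$. By Lemma \ref{LR}, its conjugate commutes, up to an exponentially small
error, with all unitaries on sites $\leq\frac12ce^{-vt}p$. By the same lemma for the inverse
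evolution, this also holds for unitaries on sites $\geq2Ce^{vt}p$. Averaging over these unitaries
gives the required $B'$.

\emph{Step 1: $K_1$ commutes with $P$ up to an exterior operator.}
We have
\[ [H,K_1]=\sum_{j=1}^{n-2}[h_j,h_{j+1}]-(n-2)[h_{n-1},h_n]. \]
In $Z=[H,[H,K_1]]$, the bulk terms with three different bonds cancel by the Jacobi identity. The
other bulk terms telescope by \eqref{Resh}. So $Z$ is self-adjoint, has norm $O(n)$, and is supported
within a bounded distance of $\{0,n\}$.

Choose a smooth even real function $\chi$, supported in $(-\gamma,\gamma)$ and equal to $1$ near $0$.
All derivatives of $(1-\chi(E))/E^2$ are integrable. Hence this function equals
$\int w(s)e^{isE}ds$, with $w$ real, bounded and rapidly decreasing. Put
$Y=\int w(s)\alpha_s(Z)\,ds$. This operator is self-adjoint, and it is exterior by the ordinary
Lieb--Robinson bound \cite{LR}. By \eqref{GNS},
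\[ YP=(1-\chi(H_\omega))K_1P=(1-P)K_1P . \]
Therefore $\widetilde K=K_1-Y$ commutes with $P$. For interior $B$, Duhamel's formula gives
\begin{equation}\label{duh}
\|e^{-is\widetilde K}Be^{is\widetilde K}-e^{-isK_1}Be^{isK_1}\|
\leq\int_0^s\|[Y,e^{-irK_1}Be^{irK_1}]\|\,dr\approx0 .
\end{equation}

\emph{Step 2: the two boosts agree on the range of $P$.}
The operator $A(s)=e^{isK_0}Ae^{-isK_0}$ is local and interior. Since $K(s)-K_0$ is exterior,
Duhamel's formula and Lemma \ref{ode} give $G(t)AG(t)^{-1}\approx A(t)$. Hence
\[
U(t)AU(t)^{-1}\approx e^{-itK_1}A(t)e^{itK_1}
=A+i\int_0^te^{-isK_1}[H_n,A(s)]e^{isK_1}\,ds .
\]
Now $[H_n,A(s)]\approx[H,A(s)]$, and this operator is interior. By \eqref{duh} we may replace
$K_1$ by $\widetilde K$ in the integral. After compression by $P$, the integrand becomes
$e^{-is\widetilde K}P[H,A(s)]Pe^{is\widetilde K}$, which vanishes by \eqref{GNS}.
This proves \eqref{claim}.
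\end{proof}

\subsection{Proof of Theorem \ref{infinite}}
Suppose that $\spec H_\omega\subset\{0\}\cup[\gamma,\infty)$. Apply Lemma \ref{bulk} with $m=1$ to the
clock and shift matrices. We obtain local unitaries $A,B$ with
\[ AB=e^{2\pi i/d}BA,\qquad \|[H,A]\|,\ \|[H,B]\|,\ \|[H,AB]\|\leq\varepsilon . \]
By \eqref{GNS}, $\|(1-P)AP\|\leq\varepsilon/\gamma$. The same bound holds for $B$, for $AB$, and for
all translates of $B$. Choose $k$ such that $B'=\tau^k(B)$ commutes with $A$. By Lemma \ref{trans},
$PBP=PB'P$. Up to errors $O(\varepsilon/\gamma)$, therefore,
\[ PABP=PAP\cdot PB'P=PAB'P=PB'AP=PBP\cdot PAP=PBAP . \]
So $|1-e^{-2\pi i/d}|\,\|PABP\|=O(\varepsilon/\gamma)$. But $P\neq0$ and $AB$ is unitary, so
$\|PABP\|\geq1-\varepsilon/\gamma$. For small $\varepsilon$ this is a contradiction.

Now let $\omega$ be pure and translation invariant, and let $\lambda,\mu\in\spec H_\omega$. By time
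averaging, choose quasi-local $A,B$ whose energy transfers lie within $\varepsilon$ of $\lambda,\mu$,
with $A\Omega\neq0$ and $B\Omega\neq0$. Pure states cluster \cite{BR}, so
$\|\tau^k(A)B\Omega\|\to\|A\Omega\|\,\|B\Omega\|$ as $k\to\infty$. Thus $\spec H_\omega$ is closed
under addition. It is a closed set containing arbitrarily small positive numbers, so it equals
$[0,\infty)$. \qed

\section{The gap on a ring}

\subsection{Statement}

\begin{thm}\label{ring}
Let $V$ be an admissible $Y_\hbar(\g)$-module. Let $\gamma_L$ be the difference of the two lowest
eigenvalues, counted with multiplicity, of $\pm\sum_{j\in\mathbb Z/L}h_j$ on $V^{\otimes L}$.
There is a constant $C$, depending only on $V$, such that
\[ \gamma_L\leq C\,\frac{\log L}L\qquad(L\geq2). \]
\end{thm}

We treat the sign $+$. The other sign only changes signs in the identities below. Let $H$ be the
Hamiltonian minus its lowest eigenvalue, and put $\gamma=\min(\gamma_L,1)$. We may assume that $L$ is
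large and that $\gamma\geq1/L$. The normalized ground vector $\Omega$ is then unique up to a phase.
Hence it is $\g$-invariant and is an eigenvector of the rotation of the ring. We write $H^{-1}$ for
the inverse of $H$ on $\Omega^\perp$.

For an interval $I$ of the ring, with its linear order, put
\[
Q_I^a=\sum_{j\in I}x_j^a,\qquad
J_I^a=\sum_{j\in I}y_j^a+\sum_{j<k\in I}f_{abc}\,x_j^bx_k^c .
\]
By \eqref{local}, if $j$ and $j+1$ are consecutive in $I$, then
\begin{equation}\label{inside}
[h_j,J_I^a]=i(x_j^a-x_{j+1}^a).
\end{equation}
The vectors $[h_j,x_j^a]\Omega$ transform in the adjoint representation, so they are orthogonal to
$\Omega$. Define
\[ \xi_j^a=H^{-1}[h_j,x_j^a]\Omega,\qquad N^2=\sum_a\|\xi_j^a\|^2 . \]
The number $N$ does not depend on $j$. Since $[H,Q^a_{(j,k]}]=[h_k,x_k^a]-[h_j,x_j^a]$, we have
\begin{equation}\label{charge}
Q^a_{(j,k]}\Omega=\xi_k^a-\xi_j^a .
\end{equation}
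We shall prove
\begin{equation}\label{two}
cL^{-4}\leq N^2\leq L^Ce^{-c\gamma L},
\end{equation}
which implies the theorem.

\subsection{The lower bound}
Let $J^a$ and $\widetilde J^a$ be the operators $J^a_I$ for the whole ring, ordered as $1,\dots,L$
and as $2,\dots,L,1$. Let $Q^a$ be the total charge. Then
\[ J^a-\widetilde J^a=2f_{abc}\,x_1^bQ^c-i\kappa x_1^a . \]
Apply \eqref{inside} to $J^a$ for the bonds $1,\dots,L-1$, and to $\widetilde J^a$ for the bond $0$.
The right-hand sides sum to zero. Hence $[H,J^a]=[h_0,J^a-\widetilde J^a]$. As $Q^c$ commutes with
$h_0$ and annihilates $\Omega$, we obtain
\begin{equation}\label{JO}
J^a\Omega=i\kappa\,\xi_0^a .
\end{equation}

Let $\Pi$ be the projection onto $(V^\g)^\perp$ at the site $1$. By \eqref{charge},
$\|x_1^a\Omega\|\leq2N$, and hence $\|\Pi\Omega\|\leq CN$. The operator $J^a-y_1^a$ commutes with $\Pi$
and has norm $O(L^2)$. Also $y^aV^\g\subset(V^\g)^\perp$, because the $y^a$ transform in the adjoint
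representation. Therefore
\[ y_1^a\Omega=\Pi J^a\Omega-(J^a-y_1^a)\Pi\Omega+(1-\Pi)y_1^a\Pi\Omega , \]
and \eqref{JO} gives $\|y_1^a\Omega\|\leq CL^2N$. Since $V$ has no trivial submodule, the operator
$\sum_a\bigl((x^a)^2+(y^a)^2\bigr)$ is positive definite on $V$. So $N\geq cL^{-2}$.

\subsection{The Schwinger term}
Let $\ell=\lfloor L/4\rfloor$, and consider the intervals
\[ A=(0,\ell],\qquad B=(\ell,2\ell],\qquad I=(0,2\ell],\qquad I'=(\ell,3\ell]. \]
We have $J_I^a=J_A^a+J_B^a+f_{abc}Q_A^bQ_B^c$ and $[Q_B^a,J_B^a]=0$. Summing over $a$, we get
\begin{equation}\label{schw}
[Q_{I'}^a,J_I^a]=-i\kappa\,Q_A^aQ_B^a .
\end{equation}
We compare the expectations of the two sides in $\Omega$. Call a quantity \emph{negligible} if it is
bounded by $L^Ce^{-c\gamma L}$. Say that a vector is \emph{located at} a set $S$ of sites if it differs
negligibly from $X\Omega$, where $\|X\|\leq L^C$ and $X$ is supported within distance $L/10$ of $S$.
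Appendix B gives two facts:
\begin{enumerate}
\item $\xi_j^a$ and $H^{-1}\xi_j^a$ are located at $j$;
\item if two vectors are located at disjoint subsets of $\{0,\ell,2\ell,3\ell\}$, and one of them is
orthogonal to $\Omega$, then their inner product is negligible.
\end{enumerate}

For the right-hand side of \eqref{schw}, formula \eqref{charge} gives
\[
\langle\Omega,Q_A^aQ_B^a\Omega\rangle
=\langle\xi_\ell^a-\xi_0^a,\xi_{2\ell}^a-\xi_\ell^a\rangle=-N^2+\text{negligible}.
\]
The expectation of the left-hand side is $2i$ times the imaginary part of
\begin{equation}\label{pair}
\langle Q_{I'}^a\Omega,J_I^a\Omega\rangle
=\langle H^{-1}(\xi_{3\ell}^a-\xi_\ell^a),[H,J_I^a]\Omega\rangle .
\end{equation}
By \eqref{inside},
\[ [H,J_I^a]=i(x_1^a-x_{2\ell}^a)+[h_0,J_I^a]+[h_{2\ell},J_I^a]. \]
Here $[h_0,J_I^a]=[h_0,y_1^a]+f_{abc}[h_0,x_1^b](Q_I^c-x_1^c)$, and there is a similar formula at the
other end. Thus $[H,J_I^a]=X^a+X^{ac}Q_I^c$, where $X^a$ and $X^{ac}$ are bounded uniformly in $L$ and
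act on the sites $0,1,2\ell,2\ell+1$. By \eqref{charge} and (1), the vector $[H,J_I^a]\Omega$ is
located at $\{0,2\ell\}$. The other vector in \eqref{pair} is located at $\{\ell,3\ell\}$ and is
orthogonal to $\Omega$. By (2), the pairing \eqref{pair} is negligible.

Hence $N^2$ is negligible. This proves \eqref{two} and Theorem \ref{ring}. \qed

\section{Discussion}

Some hypothesis on the large rapidity behaviour is necessary. The ferromagnetic XXZ chain with
anisotropy greater than $1$ has a regular unitary $R$-matrix which is periodic in $t$, and its fully
polarized states are gapped. In the periodic case $b(t)$ does not decay, and Theorem \ref{main}
produces no almost conserved spins.

We have not proved uniqueness of the antiferromagnetic ground state, nor determined critical
exponents, nor constructed an action of the Yangian double on the infinite chain. The rates in
Corollaries \ref{levels} and \ref{free} are weaker than the orders $1/n$ and $T^2$ which conformal
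field theory predicts. They come from an operator norm estimate, which uses nothing about the ground
state. We expect that the logarithm in Theorem \ref{ring} can be removed. It would also be of interest
to relate the expectation of \eqref{schw} to the level of the Yangian double.

\appendix
\section{A propagation bound for growing couplings}

We adapt the argument of Lieb and Robinson \cite{LR} to couplings which grow linearly.

\begin{lemma}\label{LR}
Let $K(r)=\sum_{j\geq1}k_j(r)$ be a finite sum, where $k_j(r)$ is self-adjoint, is continuous in $r$,
and acts on the sites $j,j+1$. Suppose that $\|k_j(r)\|\leq j\|h\|$ for $j<p$. Let $Y(r)$ solve
$Y'=-i[K(r),Y]$, with $Y(s)$ supported on sites $\geq p$. If $m\geq1$ and $X$ is supported on sites
$\leq m$, then
\[ \|[Y(r),X]\|\leq2\|X\|\,\|Y(s)\|\exp\bigl(m-pe^{-v|r-s|}\bigr). \]
\end{lemma}

\begin{proof}
We may assume that $r\geq s$ and $\|Y(s)\|=1$. Let $c_j(r)\leq1$ be the supremum of
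$\frac12\|[Y(r),X]\|$ over $X$ of norm at most $1$ supported on sites $\leq j$.

Fix $j<p$, a time $r$, and such an $X$. Put $M=K-k_j$, and let $X(\rho)$ solve $X'=-i[M,X]$ with
$X(r)=X$. Then $X(\rho)$ is still supported on sites $\leq j$. The operator $Z=[Y(\rho),X(\rho)]$
vanishes at $\rho=s$ and satisfies
\[ Z'=-i[M,Z]-i[[k_j,Y],X(\rho)]. \]
The first term generates a unitary conjugation. Hence
\[ c_j(r)\leq2j\|h\|\int_s^rc_{j+1}(\rho)\,d\rho\qquad(1\le j<p). \]

Put $z(r)=pe^{-v(r-s)}$. We show $c_j(r)\leq e^{j-z(r)}$ by downward induction on $j$. This is trivial
if $z(r)\leq j$, and in particular for $j\geq p$. Otherwise $z(\rho)\geq j$ on $[s,r]$. Since
$v=2e\|h\|$,
\[
2j\|h\|\,e^{j+1-z(\rho)}\leq vz(\rho)\,e^{j-z(\rho)}=\frac d{d\rho}\,e^{j-z(\rho)} .
\]
Integration completes the induction.
\end{proof}

\section{Two facts on gapped rings}

We keep the notation of Section 5, so that $1/L\leq\gamma\leq1$. Fact (2) follows from the exponential
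clustering theorem \cite{HK,NS06}. In our setting it states that, for operators $X,Y$ whose supports are
at distance at least $cL$,
\[
\bigl|\langle\Omega,XY\Omega\rangle-\langle\Omega,X\Omega\rangle\langle\Omega,Y\Omega\rangle\bigr|
\leq L^Ce^{-c'\gamma L}\|X\|\,\|Y\| ,
\]
with constants depending only on $c$ and $\|h\|$. Fact (1) is the following lemma.

\begin{lemma}
Let $X$ act on the sites $j,j+1$, with $\|X\|\leq C$ and $X\Omega\perp\Omega$. Then $H^{-1}X\Omega$ and
$H^{-2}X\Omega$ are located at $j$.
\end{lemma}

\begin{proof}
Put $\sigma^2=L/\gamma\leq L^2$, and let $\varphi$ be the centred Gaussian density of variance
$\sigma^2$. Then
\[
F(E)=\frac{1-e^{-\sigma^2E^2/2}}E=\int w(s)e^{isE}ds,\qquad
w(s)=-i\operatorname{sgn}(s)\int_{|s|}^\infty\varphi .
\]
Put $w_1=w$ and $w_2=w*w$, so that $|w_k(s)|\leq C\sigma e^{-s^2/(4\sigma^2)}$. For $k=1,2$,
\[ F(H)^kX\Omega=\int w_k(s)\,e^{isH}Xe^{-isH}\,ds\;\Omega . \]
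For $E\geq\gamma$ we have $|F(E)^k-E^{-k}|\leq2L^2e^{-\gamma L/2}$. So the left-hand side differs
negligibly from $H^{-k}X\Omega$. The times $|s|\geq cL$ contribute negligibly to the integral. If $c$ is
small and $|s|\leq cL$, the Lieb--Robinson bound approximates $e^{isH}Xe^{-isH}$ by an operator supported
within $L/10$ of $j$, with an error exponentially small in $L$.
\end{proof}

\end{document}
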